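\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thma}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\P{\mathcal{P}}
\def\Q{\mathcal{Q}}
\def\C{\mathcal{C}}
\def\D{\mathscr{D}}
\def\J{\mathsf{J}}
\def\one{\mathbf{1}}

\title[Polynomial Carleson operators of Radon type]{A smoothing inequality and\\ polynomial Carleson operators of Radon type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20, 42B25, 44A12, 37A30}

\begin{document}

\begin{abstract}
We prove $L^p$ bounds, $1<p<\infty$, for singular Radon transforms along polynomial mappings, maximally modulated by any graded space of non-resonant polynomial phases. This settles the non-resonant case of a problem of Pierce and Yung in every dimension. The main step is a smoothing inequality for averages whose polynomial phase depends measurably on the base point.

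The same inequality gives $L^2$ bounds for singular integrals along certain measurably varying surfaces, and a uniform Wiener--Wintner theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Pi_d$ be the space of real polynomials on $\R^n$ of degree at most $d$ that vanish at the origin. Given $\gamma=(\gamma_1,\dots,\gamma_m)\in\Pi_d^m$ and a cutoff function $\eta$, form the averages
\begin{equation}\label{eq:A}
A_Pf(z)=\int_{\R^n}f(z-\gamma(y))\,e(P(y))\,\eta(y)\,dy\qquad(z\in\R^m,\ P\in\Pi_d),
\end{equation}
where $e(x)=e^{2\pi ix}$. If $P=\xi\cdot\gamma$ for some $\xi\in\R^m$, then the oscillation can be absorbed into a modulation of $f$. Such phases are called \emph{resonant}. If a fixed phase $P$ is far from all resonant ones, then $A_P$ has small norm on $L^2$ by van der Corput's lemma.

We ask whether this remains true when $P$ is chosen from a linear space $\P$ in an arbitrary measurable way, depending on $z$. Stein and Wainger \cite{SW01} gave an answer for $\gamma(y)=y$. For curved $\gamma$, answers have been available only for special surfaces and special spaces of phases.

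Theorem~\ref{thm:smoothing} below shows that resonance is the only obstruction, for every polynomial mapping $\gamma$. Its proof develops the method introduced by Christ, Durcik and Roos \cite{CDR21} for their trilinear smoothing inequality. The principal consequence is Theorem~\ref{thm:main}, on polynomial Carleson operators, and we begin with it.

\subsection{Polynomial Carleson operators along surfaces}

Let $K\in C^1(\R^n\setminus\{0\})$ satisfy
\begin{equation}\label{eq:K}
|y|^n|K(y)|+|y|^{n+1}|\nabla K(y)|\le1,\qquad \sup_{0<a<b}\Big|\int_{a<|y|<b}K(y)\,dy\Big|\le1 .
\end{equation}
For a subspace $\P\subset\Pi_d$ and $f\in C_c(\R^m)$, define
\[
\C f(z)=\sup_{P\in\P}\ \sup_{0<a<b}\Big|\int_{a<|y|<b}f(z-\gamma(y))\,e(P(y))\,K(y)\,dy\Big| .
\]
A subspace of $\Pi_d$ is \emph{graded} if it is spanned by homogeneous polynomials.

\begin{thma}\label{thm:main}
Let $V,\P$ be nonzero graded subspaces of $\Pi_d$ with $V\cap\P=\{0\}$, and let $p\in(1,\infty)$. There exists $C=C(V,\P,p)$ such that
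\[
\|\C f\|_{L^p(\R^m)}\le C\|f\|_{L^p(\R^m)}
\]
for every $m\ge1$, every $\gamma\in V^m$ and every $K$ satisfying \eqref{eq:K}.
\end{thma}

\begin{corollary}\label{cor:paraboloid}
For all $n\ge1$ and $d\ge 3$, the operator $\C$ associated with the paraboloid $\gamma(y)=(y,|y|^2)$ and the space
\[
\P=\{P\in\Pi_d:\ \nabla P(0)=0,\ \Delta P(0)=0\}
\]
is bounded on $L^p(\R^{n+1})$ for $1<p<\infty$.
\end{corollary}

This space is complementary to the span of $y_1,\dots,y_n,|y|^2$, so every larger space contains a resonant phase. For $n=1$ the corollary bounds the operator
\begin{equation}\label{eq:planar}
f\mapsto\sup_{a_3,\dots,a_d\in\R}\Big|\,\mathrm{p.v.}\int_\R f(x_1-t,x_2-t^2)\,e(a_3t^3+\dots+a_dt^d)\,\frac{dt}t\Big| .
\end{equation}
Theorem~\ref{thm:main} also applies to a monomial curve $(t^{k_1},\dots,t^{k_m})$ with all phases that omit the exponents $k_i$. It applies as well to any polynomial mapping of degree $D$, with all phases that vanish to order $D+1$ at the origin.

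For $\gamma(y)=y$, Theorem~\ref{thm:main} is the theorem of Stein and Wainger \cite{SW01} on phases without linear terms. Linear terms were later included, using time-frequency analysis, by Lie \cite{Lie20} and Zorin-Kranich \cite{Zor21}.

Pierce and Yung \cite{PY19} posed the corresponding problem for the paraboloid. They proved boundedness when $n\ge2$ and $\P$ is spanned by $p_2,\dots,p_d$. Here $p_j$ is one fixed homogeneous polynomial of degree $j$, and $p_2$ is not a nonzero multiple of $|y|^2$. Anderson, Maldague, Pierce and Yung \cite{AMPY24} extended this to nondegenerate quadratic forms of any signature. Zhu \cite{Zhu26} recently used their framework to treat certain spaces of homogeneous phases.

In the plane, Guo, Pierce, Roos and Yung \cite{GPRY17} studied phases whose coefficients depend on only one of the two variables. Beltran, Guo and Hickman \cite{BGH24} bounded \eqref{eq:planar} for $d=3$. Hsu and Lie \cite{HL24} treated one non-resonant monomial phase along a planar monomial curve, allowing real exponents. To our knowledge, Theorem~\ref{thm:main} is new already for \eqref{eq:planar} with $d=4$, and Corollary~\ref{cor:paraboloid} is new in every dimension.

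We do not treat resonant phases. That part of the problem of Pierce and Yung requires time-frequency analysis and, as far as we know, is open in general. Important cases are due to Becker \cite{Bec23} and to Hsu and Lie \cite{HL26}. Becker \cite{Bec24} also proved bounds with an arbitrarily small loss of derivatives.

\subsection{Further applications}

The first application concerns surfaces that vary from point to point with no regularity. For planar curves, estimates of this kind appear in \cite{GHLR17}.

\begin{thma}\label{thm:variable}
Let $\gamma,\P,K$ be as in Theorem~\ref{thm:main}, and let $z\mapsto P_z$ be a measurable map from $\R^m$ to $\P$. The operators
\[
F\mapsto\int_{a<|y|<b}F\big(z-\gamma(y),\,x-P_z(y)\big)K(y)\,dy
\]
are bounded on $L^2(\R^m_z\times\R_x)$, uniformly in $0<a<b$ and in the map $z\mapsto P_z$.
\end{thma}

The second is a Wiener--Wintner theorem that needs no assumption concerning eigenfunctions or nilfactors.

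\begin{thma}\label{thm:WW}
Let $\gamma_1,\dots,\gamma_m\in\Pi_d$ be homogeneous and linearly independent, and let $\P\subset\Pi_d$ be a graded subspace meeting their span only in $0$. Let $(S^w)_{w\in\R^m}$ be a measurable, measure-preserving action on a probability space $X$. Suppose that $f\in L^p(X)$, $1<p<\infty$, has conditional expectation zero with respect to the invariant sets. Then for almost every $x\in X$,
\[
\lim_{r\to\infty}\ \sup_{P\in\P}\Big|r^{-n}\int_{|y|<r}f(S^{\gamma(y)}x)\,e(P(y))\,dy\Big|=0 .
\]
\end{thma}

\subsection{A smoothing inequality}

Let $\|P\|$ be the sum of the absolute values of the coefficients of $P$. An \emph{amplitude} is a function $\eta$ supported in $B=\{|y|\le2\}$ with $\|\eta\|_{C^1}\le1$. All of the results above follow from the next one, which assumes no homogeneity.

\begin{thma}\label{thm:smoothing}
Let $\gamma_1,\dots,\gamma_m\in\Pi_d$ be linearly independent, and let $\P\subset\Pi_d$ be a subspace meeting their span only in $0$. There exist $\sigma\in(0,1)$ and $C<\infty$ such that for every amplitude $\eta$ and every $f\in L^2(\R^m)$,
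\begin{equation}\label{eq:smoothing}
\Big\|\sup_{P\in\P}\,(1+\|P\|)^{\sigma}|A_Pf|\Big\|_{L^2}\le C\|f\|_{H^{-\sigma}} .
\end{equation}
\end{thma}

The hypothesis on $\P$ is necessary. If $0\ne P=\xi\cdot\gamma\in\P$ and $f(z)=e(\lambda\xi\cdot z)f_0(z)$, then $|A_{\lambda P}f|=|A_0f_0|$ for all $\lambda$.

The argument of \cite{CDR21} has two halves. Multiplicative derivatives in one coordinate reduce a trilinear form to functions modelled on
\begin{equation}\label{eq:structured}
f(u,t)=a(u)\,e(\varphi(u)t),
\end{equation}
where the frequency $\varphi$ is merely measurable. These functions are then handled by a separate argument. We keep this division, but a phase of degree $d$ survives $d$ derivatives, so the first half initially gives control only by a Gowers norm of high order. We obtain that control by Bergelson's PET induction \cite{Ber87}, with one distinguished direction as in \cite{CFH11}. We then reduce the order by the degree lowering method of Peluse \cite{Pel19} and Peluse and Prendiville \cite{PP24}; compare also \cite{KMPWW24}.

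Two observations make this work for a measurable family of phases. First, since $\P$ is a linear space, differencing in $z$ produces another measurable family in $\P$. Second, when $\varphi$ in \eqref{eq:structured} is constant, the last component of $\gamma$ turns into a phase. The pair $(\gamma,\P)$ is thereby replaced by
\[
\big((\gamma_1,\dots,\gamma_{m-1}),\ \P+\R\gamma_m\big),
\]
which is again non-resonant. This permits an induction on $m$, which takes the place of the sublevel set estimate in \cite{CDR21}.

\subsection*{Structure of the paper}
\begin{itemize}
\item In \S\ref{sec:reductions} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:smoothing}.
\item In \S\ref{sec:smoothing} we prove Theorem~\ref{thm:smoothing}. The functions \eqref{eq:structured} are treated in \S\ref{sec:structured}, degree lowering in \S\ref{sec:lowering}, and the PET induction in \S\ref{sec:PET}.
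\item In \S\ref{sec:applications} we prove Theorems~\ref{thm:variable} and~\ref{thm:WW}.
\item In \S\ref{sec:open} we list some remaining questions.
\end{itemize}

\subsection*{Notation}
Constants $c,C>0$, and those implicit in $\lesssim$, may change between occurrences. They may depend on $n,d,\gamma,\P$, on Lebesgue exponents and on the order of a Gowers norm. They never depend on the functions, the amplitude or the choice of phases. We write $\T=\R/\Z$, and $\T^0$ is a point of mass one. All functions are taken to be Borel.

We use van der Corput's estimate in the following form \cite[Proposition 2.1]{SW01}. If $\phi\in C^1$ is supported in a fixed ball and $P\in\Pi_d$, then
\begin{equation}\label{eq:vdc}
\Big|\int_{\R^n}e(P(y))\phi(y)\,dy\Big|\lesssim(1+\|P\|)^{-1/d}\|\phi\|_{C^1}.
\end{equation}

\section{Preliminary reductions}\label{sec:reductions}

Here we assume Theorem~\ref{thm:smoothing} and prove Theorem~\ref{thm:main}. The organization by the size of the phase follows \cite{SW01,PY19}.

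\subsection{Lifting}
Let $\gamma^0=(\gamma^0_1,\dots,\gamma^0_k)$ be a basis of $V$ consisting of homogeneous polynomials. Then $\gamma=L\gamma^0$ for a linear map $L:\R^k\to\R^m$. By the usual transference argument, it suffices to treat $\gamma^0$.

Indeed, restrict the supremum defining $\C$ to $b\le b_0$, and put $R_0=\sup_{|y|\le b_0}|\gamma^0(y)|$. Let $F_z(w)=f(z+Lw)\chi(w)$, where $0\le\chi\le1$ is continuous, equals one for $|w|\le R+R_0$, and vanishes for $|w|\ge R+R_0+1$. If $\C^0$ denotes the operator for $\gamma^0$, then $\C f(z+Lw)\le\C^0F_z(w)$ for $|w|\le R$. Integrate the $p$th power in $w$ and $z$, and let first $R$ and then $b_0$ tend to infinity.

From now on in this section, the $\gamma_i$ are linearly independent and homogeneous, of degrees $d_i\ge1$. Put $\delta_rz=(r^{d_1}z_1,\dots,r^{d_m}z_m)$, so that $\gamma(ry)=\delta_r\gamma(y)$. We use the classical fact that the operators
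\[
Mf(z)=\sup_{r>0}r^{-n}\!\int_{|y|<r}|f(z-\gamma(y))|\,dy,\qquad
H_*f(z)=\sup_{0<a<b}\Big|\int_{a<|y|<b}f(z-\gamma(y))K(y)\,dy\Big|
\]
are bounded on $L^p$ for $1<p<\infty$; see \cite[Chapter XI]{Ste93} and \cite{DR86}.

\subsection{Small phases}
Choose a smooth $\psi$ supported in $\{\frac12\le|y|\le2\}$ with $\sum_{j\in\Z}\psi(2^{-j}y)=1$ for $y\ne0$. Set
\[
T_{j,P}f(z)=\int f(z-\gamma(y))\,e(P(y))\,\psi(2^{-j}y)K(y)\,dy,\qquad P_j(y)=P(2^jy).
\]
Up to an error $O(Mf)$, a truncated integral in the definition of $\C f$ is a sum of $T_{j,P}f$ over an interval of integers $j$.

Since $P(0)=0$, we have $\|P_{j+1}\|\ge2\|P_j\|$. The indices with $\|P_j\|<1$ therefore form an interval, and the sum of $\|P_j\|$ over them is at most $2$. For these indices $|T_{j,P}f-T_{j,0}f|\lesssim\|P_j\|Mf$. Also, for each $l\ge0$ at most one $j$ satisfies $2^l\le\|P_j\|<2^{l+1}$. Hence
\[
\C f\lesssim H_*f+Mf+\sum_{l\ge0}\C_lf,\qquad
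\C_lf=\sup_{j\in\Z}\ \sup_{P\in\P,\ \|P_j\|\ge2^l}|T_{j,P}f| .
\]
We have $\C_lf\lesssim Mf$. By Marcinkiewicz interpolation, it is thus enough to show that
\begin{equation}\label{eq:Cl}
\|\C_lf\|_2\lesssim2^{-cl}\|f\|_2 .
\end{equation}

Rescaling gives
\begin{equation}\label{eq:rescale}
(T_{j,P}f)\circ\delta_{2^j}=A_{P_j}(f\circ\delta_{2^j}),
\end{equation}
with cutoff $\eta(y)=2^{jn}\psi(y)K(2^jy)$. This cutoff is a bounded multiple of an amplitude, and $P_j\in\P$ because $\P$ is graded.

Let $\Phi$ be a Schwartz function on $\R^m$ with $\widehat\Phi=1$ on the unit ball, and let $S_j$ have Fourier multiplier $\widehat\Phi(\delta_{2^j}\xi)$. In the $j$th term of $\C_lf$ we split $f=S_jf+(f-S_jf)$.

\subsection{Low frequencies}
By \eqref{eq:vdc}, the operator $f\mapsto A_P(\Phi*f)$ has a convolution kernel satisfying
\[
\Big|\int\Phi(w-\gamma(y))e(P(y))\eta(y)\,dy\Big|\lesssim\|P\|^{-1/d}\prod_{i=1}^m(1+|w_i|)^{-2}.
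\]
By \eqref{eq:rescale}, if $\|P_j\|\ge2^l$ then $|T_{j,P}S_jf|$ is at most $C2^{-l/d}$ times the strong maximal function of $f$. This contribution satisfies \eqref{eq:Cl}.

\subsection{High frequencies}
Replace the supremum over $j$ by an $\ell^2$ sum. Theorem~\ref{thm:smoothing} and \eqref{eq:rescale} give
\[
\sum_j\Big\|\sup_{P\in\P,\ \|P_j\|\ge2^l}|T_{j,P}(f-S_jf)|\Big\|_2^2
\lesssim2^{-2\sigma l}\int_{\R^m}\ \sum_{j:\,|\delta_{2^j}\xi|\ge1}|\delta_{2^j}\xi|^{-2\sigma}\,|\widehat f(\xi)|^2\,d\xi .
\]
The inner sum is $O(1)$, since $|\delta_{2^{j+1}}\xi|\ge2|\delta_{2^j}\xi|$. This proves \eqref{eq:Cl}, and with it Theorem~\ref{thm:main}.

\section{A smoothing inequality}\label{sec:smoothing}

We now prove Theorem~\ref{thm:smoothing}. By equivalence of norms in finite dimensions, its hypotheses imply
\begin{equation}\label{eq:nonres}
\|P-\xi\cdot\gamma\|\gtrsim\|P\|+|\xi|\qquad(P\in\P,\ \xi\in\R^m).
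\end{equation}
Formula \eqref{eq:A} also defines $A_P$ on functions on $\T^m$, and most of the proof takes place there. Put $N=\dim\P$. Phases of moderate size are easily handled.

\begin{lemma}\label{lem:bounded}
On both $\R^m$ and $\T^m$, for all $\lambda\ge1$,
\[
\Big\|\sup_{P\in\P,\ \|P\|\le\lambda}|A_Pf|\Big\|_2\lesssim\lambda^N\|f\|_{H^{-1/d}} .
\]
\end{lemma}

\begin{proof}
Identify $\P$ with $\R^N$ and cover $\{\|P\|\le\lambda\}$ by $O(\lambda^N)$ unit cubes. On each such cube $Q$, the fundamental theorem of calculus gives
\[
\sup_{P\in Q}|A_Pf|\le\sum_{\beta\in\{0,1\}^N}\int_Q|\partial_P^\beta A_Pf|\,dP .
\]
The operator $\partial_P^\beta A_P$ has the form \eqref{eq:A}, with $\eta$ multiplied by a fixed polynomial. By \eqref{eq:vdc} and \eqref{eq:nonres}, its Fourier multiplier is $O((1+|\xi|)^{-1/d})$. Now apply Minkowski's inequality and Plancherel's theorem.
\end{proof}

Call $\gamma$ \emph{triangular} if for each $j\le m$ there exist $v_j\in\R^n\setminus\{0\}$ and $D_j\ge1$ with the following two properties.
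\begin{itemize}
\item As a polynomial in $s$, $\gamma_j(y+sv_j)$ has degree $D_j$, with leading coefficient independent of $y$.
\item For $i<j$, the polynomial $\gamma_i(y+sv_j)$ has degree less than $D_j$ in $s$.
\end{itemize}
Every subspace $W\subset\Pi_d$ has a triangular basis. To see this, let $D$ be the largest degree occurring in $W$. For $q\in W$, the coefficient of $s^D$ in $q(y+sv)$ is the value at $v$ of the degree $D$ part of $q$. For suitable $v$ this is a nonzero linear functional on $W$. Take the last basis element outside its kernel, and repeat the construction with the kernel in place of $W$.

\begin{proposition}\label{prop:torus}
Let $m\ge0$. Suppose that $\gamma,\P$ satisfy the hypotheses of Theorem~\ref{thm:smoothing} and that $\gamma$ is triangular. There exists $\sigma>0$ such that for all $\lambda\ge1$ and all amplitudes,
\begin{equation}\label{eq:torus}
\Big\|\sup_{P\in\P,\ \|P\|\ge\lambda}|A_Pf|\Big\|_{L^2(\T^m)}\lesssim\lambda^{-\sigma}\|f\|_{L^2(\T^m)} .
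\end{equation}
\end{proposition}

Let us check that this implies Theorem~\ref{thm:smoothing}. After a linear change of variables in $\R^m$, we may assume that $\gamma$ is triangular and that $|\gamma|\le\frac18$ on $B$. The values of $A_Pf$ on a cube of side $\frac14$ then depend only on the restriction of $f$ to the concentric cube of side $\frac12$. Periodizing this restriction and summing over a grid of cubes yields \eqref{eq:torus} on $\R^m$.

Now let $\widehat f$ be supported where $2^k\le1+|\xi|<2^{k+1}$, and restrict the supremum to $2^l\le1+\|P\|<2^{l+1}$, where $k,l\ge0$. By \eqref{eq:torus} and Lemma~\ref{lem:bounded}, the $L^2$ norm of this supremum is at most a constant times
\[
\min(2^{-\sigma l},2^{Nl-k/d})\,\|f\|_2\le2^{-c(k+l)}\|f\|_2 .
\]
Summing over $k$ and $l$ gives \eqref{eq:smoothing}, with a smaller $\sigma$.

We prove Proposition~\ref{prop:torus} by induction on $m$. The case $m=0$ is \eqref{eq:vdc}. Let $m\ge1$, and write
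\[
z=(u,t)\in\T^{m-1}\times\T,\qquad\gamma=(\gamma',\gamma_m),\qquad\P'=\P+\R\gamma_m .
\]
Let $A'_P$ be the averages on $\T^{m-1}$ associated with $\gamma'$. The mapping $\gamma'$ is triangular, and $\P'$ meets the span of its components only in $0$. The induction hypothesis and Lemma~\ref{lem:bounded} therefore give, for all $\lambda\ge1$,
\begin{align}
\Big\|\sup_{P\in\P',\ \|P\|\ge\lambda}|A'_PF|\Big\|_2&\lesssim\lambda^{-\sigma}\|F\|_2,\label{eq:ind1}\\
\Big\|\sup_{P\in\P}|A'_PF|\Big\|_2&\lesssim\lambda^{-\sigma}\|F\|_2+\lambda^N\|F\|_{H^{-1/d}}.\label{eq:ind2}
\end{align}
We also fix $p_0\in(1,2)$ such that $L^{p_0}$ embeds in $H^{-1/d}$ on both $\T^{m-1}$ and $\T^m$.

\subsection{A basic estimate}\label{sec:basic}

Let $z\mapsto P_z$ be a measurable map from $\T^m$ to $\P$, let $|g|\le1$, and let $\eta$ be an amplitude. The \emph{dual function} with data $(g,P,\eta)$ is
\begin{equation}\label{eq:dual}
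G(w)=\int_BG_y(w)\,dy,\qquad G_y(w)=g(w+\gamma(y))\,e\big(P_{w+\gamma(y)}(y)\big)\,\eta(y).
\end{equation}
It satisfies $|G|\lesssim1$ and
\begin{equation}\label{eq:duality}
\int_{\T^m}fG=\int_{\T^m}g(z)\,A_{P_z}f(z)\,dz .
\end{equation}

We take multiplicative derivatives in the last coordinate: $\D_hF(u,t)=F(u,t+h)\overline{F(u,t)}$. For $h\in\T^\ell$ put $\D_h=\D_{h_1}\cdots\D_{h_\ell}$. With $\J$ denoting complex conjugation,
\[
\D_hF(u,t)=\prod_{\omega\in\{0,1\}^\ell}\J^{\ell-|\omega|}F(u,t+\omega\cdot h).
\]
The same notation is used for functions of $t$ alone. The Gowers norms are given by $\|F\|_{U^\ell}^{2^\ell}=\iint\D_hF(t)\,dt\,dh$, and we set
\[
[F]_\ell=\int_{\T^{m-1}}\|F(u,\cdot)\|_{U^\ell(\T)}^{2^\ell}\,du .
\]
We use the standard identities (see \cite{Tao12})
\[
[F]_{\ell+r}=\int_{\T^\ell}[\D_hF]_r\,dh,\qquad
\|F\|_{U^1}=\Big|\int F\Big|,\qquad
\|F\|_{U^2}^4=\sum_{k\in\Z}|\widehat F(k)|^4 .
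\]

We also use the \emph{box inequality}, which follows from $\ell$ applications of the Cauchy--Schwarz inequality. Let $h$ range over a product of $\ell$ probability spaces, and let $|b_i|\le1$ with $b_i$ independent of $h_i$. Then
\begin{equation}\label{eq:box}
\Big|\int F(h)\prod_{i=1}^\ell b_i(h)\,dh\Big|^{2^\ell}\le\iint\prod_{\omega\in\{0,1\}^\ell}\J^{\ell-|\omega|}F(h^\omega)\,dh^0\,dh^1,
\end{equation}
where $h^\omega=(h_1^{\omega_1},\dots,h_\ell^{\omega_\ell})$.

\begin{lemma}\label{lem:PET}
There exists $\ell_0\ge2$ such that every dual function $G$ and every $f$ with $|f|\le1$ satisfy
\[
\Big|\int fG\Big|\lesssim[f]_{\ell_0}^{\,c}.
\]
\end{lemma}

The proof, which does not use non-resonance, is given in \S\ref{sec:PET}.

\subsection{Functions with one frequency in each fiber}\label{sec:structured}

The induction hypothesis is used only in the next lemma.

\begin{lemma}\label{lem:structured}
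Let $f(u,t)=a(u)e(\varphi(u)t)$, where $|a|\le1$ and $\varphi:\T^{m-1}\to\Z$ is measurable. Let $G$ be a dual function with data $(g,P,\eta)$, and let $R\ge1$. Assume at least one of the following:
\begin{enumerate}
\item $\|P_z\|\ge R$ for all $z$;
\item $|\varphi(u)|\ge R$ whenever $a(u)\ne0$.
\end{enumerate}
Then $|\int fG|\lesssim R^{-c}$.
\end{lemma}

\begin{proof}
Let $U_k=\{\varphi=k\}$, and let $\kappa\in(0,1)$ be a parameter. Call $k$ \emph{popular} if $|U_k|>\kappa$. There are at most $\kappa^{-1}$ popular values.

For a single $k$, the function $f_k(u,t)=a(u)\one_{U_k}(u)e(kt)$ satisfies
\[
A_Pf_k(u,t)=e(kt)\,A'_{P-k\gamma_m}(a\one_{U_k})(u).
\]
Unless $f_k=0$, either assumption implies $\|P_z-k\gamma_m\|\gtrsim R$ for all $z$, by \eqref{eq:nonres}. Thus \eqref{eq:duality} and \eqref{eq:ind1} give $|\int f_kG|\lesssim R^{-\sigma}$. The popular values together contribute $O(\kappa^{-1}R^{-\sigma})$.

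Let $U$ be the union of the remaining sets $U_k$, and let $I=\int\one_U(u)fG$. If $m=1$ then $U$ is empty. In general, writing $u_y=u-\gamma'(y)$, we have
\[
|I|\le\int_B\int_{\T^{m-1}}|\eta(y)|\,\one_U(u_y)\Big|\int_\T g(u,t)\,e\big(\varphi(u_y)t+P_{u,t}(y)\big)\,dt\Big|\,du\,dy .
\]
Apply the Cauchy--Schwarz inequality in $(u,y)$ and expand the square. With $F_r=\one_Ue(r\varphi)$, this gives
\[
|I|^2\lesssim\int_{\T^2}\int_{\T^{m-1}}\Big|\int F_{t-t'}(u_y)\,e\big(P_{u,t}(y)-P_{u,t'}(y)\big)\,|\eta(y)|^2\,dy\Big|\,du\,dt\,dt' .
\]
The phase $P_{u,t}-P_{u,t'}$ belongs to $\P$. Hence \eqref{eq:ind2} yields
\[
|I|^2\lesssim\lambda^{-\sigma}+\lambda^N\int_\T\|F_r\|_{H^{-1/d}}\,dr\qquad(\lambda\ge1).
\]
Now $F_r=\sum_ke(rk)\one_{U_k}$, where the sum is over the values that are not popular. Parseval's identity in $r$ gives
\[
\int_\T\|F_r\|_{H^{-1/d}}^2\,dr=\sum_k\|\one_{U_k}\|_{H^{-1/d}}^2\lesssim\sum_k|U_k|^{2/p_0}\le\kappa^{2/p_0-1}.
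\]
Taking $\lambda$ to be a small negative power of $\kappa$, we obtain $|I|\lesssim\kappa^c$. The choice $\kappa=\frac12R^{-\sigma/2}$ finishes the proof.
\end{proof}

\subsection{Lowering the degree}\label{sec:lowering}

The next argument is a fiberwise version of the one in \cite{PP24}.

\begin{lemma}\label{lem:lowering}
For each $\ell\ge1$, every dual function $G$ satisfies $[G]_{\ell+2}\lesssim[G]_{\ell+1}^{\,c}$.
\end{lemma}

\begin{proof}
Let $\delta=[G]_{\ell+2}$. Then $\delta\lesssim1$, and we may assume $\delta>0$. For $u\in\T^{m-1}$ and $h\in\T^\ell$, choose measurably an integer $\varphi(u,h)$ that maximizes
\[
\mu(u,h)=\Big|\int_\T\D_hG(u,t)\,e(-\varphi(u,h)t)\,dt\Big| .
\]
The Fourier formula for the $U^2$ norm gives $\iint\mu^2\gtrsim\delta$. So the set $E=\{\mu\ge c\delta\}$ has measure $\gtrsim\delta$, if $c$ is small. There is consequently a function $b$ with $|b|=\one_E$ such that
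\begin{equation}\label{eq:start}
\delta^2\lesssim\iiint b(u,h)\,e(-\varphi(u,h)t)\,\D_hG(u,t)\,dh\,dt\,du .
\end{equation}

Write $\Sigma h=h_1+\dots+h_\ell$. Every factor of $\D_hG(u,t)$ other than $G(u,t+\Sigma h)$ is independent of some $h_i$. Expand this one factor by \eqref{eq:dual}. For fixed $(u,t,y)$, apply \eqref{eq:box} to the function
\[
h\mapsto b(u,h)\,e(-\varphi(u,h)t)\,G_y(u,t+\Sigma h),
\]
and then apply H\"older's inequality in $(u,t,y)$. Since $\Sigma h^\omega=\Sigma h^0+\omega\cdot(h^1-h^0)$, a translation in $t$ brings the result to the form
\begin{equation}\label{eq:interchange}
\delta^{2^{\ell+1}}\lesssim\iint\Big(\int_{\T^m}a(u;h^0,h^1)\,e\big(-\Psi(u;h^0,h^1)t\big)\,G^{h^1-h^0}(u,t)\,du\,dt\Big)\,dh^0\,dh^1 .
\end{equation}
Here $|a|\le1$, the function $a$ vanishes unless $(u,h^1)\in E$, and
\[
\Psi(u;h^0,h^1)=\sum_\omega(-1)^{\ell-|\omega|}\varphi(u,h^\omega),\qquad G^h=\int_B\D_hG_y\,dy .
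\]
The function $G^h$ is again given by \eqref{eq:dual}, now with the data
\[
\D_hg,\qquad (u,t)\mapsto\sum_\omega(-1)^{\ell-|\omega|}P_{u,\,t+\omega\cdot h}\in\P,\qquad|\eta|^{2^\ell}.
\]
It is thus a bounded multiple of a dual function.

By case (2) of Lemma~\ref{lem:structured}, the region $|\Psi|\ge R$ contributes $O(R^{-c})$ to \eqref{eq:interchange}. Take $R=C\delta^{-C}$ with $C$ large. Then the set of $(u,h^0,h^1)$ with $(u,h^1)\in E$ and $|\Psi|<R$ has measure $\gtrsim\delta^{C}$. Since $\Psi$ takes integer values, we can fix $k\in\Z$ and $h^0\in\T^\ell$ such that
\[
E'=\{(u,h)\in E:\ \Psi(u;h^0,h)=k\}
\]
has measure $\gtrsim\delta^C$, with a new $C$.

With $h^0$ fixed and $h^1=h$, each $h^\omega$ with $\omega\ne(1,\dots,1)$ is independent of some $h_i$. Solving the equation $\Psi=k$ for $\varphi(u,h)$ therefore shows that $\varphi=\varphi_1+\dots+\varphi_\ell$ on $E'$. Here each $\varphi_i(u,h)$ is defined everywhere, integer valued and independent of $h_i$. As $\mu\gtrsim\delta$ on $E'$,
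\begin{align*}
\delta^C&\lesssim\iint\Big|\int_\T\D_hG(u,t)\prod_ie(-\varphi_i(u,h)t)\,dt\Big|^2\,dh\,du\\
&=\iiint\Big(\int_{\T^\ell}\D_h(\D_rG)(u,t)\prod_ie(-\varphi_i(u,h)r)\,dh\Big)\,dt\,dr\,du .
\end{align*}
In the inner integral, every factor except $\D_rG(u,t+\Sigma h)$ is independent of some $h_i$. By \eqref{eq:box}, that integral is $O(\|\D_rG(u,\cdot)\|_{U^\ell})$. H\"older's inequality now gives $\delta^C\lesssim[G]_{\ell+1}^{2^{-\ell}}$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:smoothing}}

We complete the inductive step in Proposition~\ref{prop:torus}. By linearization and \eqref{eq:duality}, it suffices to prove the following. If $\|P_z\|\ge\lambda$ for all $z$, then the linear map $g\mapsto G$ defined by \eqref{eq:dual} has norm $O(\lambda^{-c})$ on $L^2(\T^m)$.

First let $|g|\le1$. Denote by $\widehat G(u,k)$ the Fourier coefficients in $t$. For suitable measurable $\varphi$ and unimodular $a$,
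\[
[G]_2\lesssim\int\max_k|\widehat G(u,k)|\,du=\int_{\T^m}a(u)e(\varphi(u)t)\,G(u,t)\,du\,dt .
\]
Case (1) of Lemma~\ref{lem:structured} gives $[G]_2\lesssim\lambda^{-c}$. Repeated use of Lemma~\ref{lem:lowering} gives $[G]_{\ell_0}\lesssim\lambda^{-c}$. Apply Lemma~\ref{lem:PET} with $f$ a small constant multiple of $\overline G$. We conclude that
\begin{equation}\label{eq:Linfty}
\|G\|_2\lesssim\lambda^{-c}\|g\|_\infty .
\end{equation}

On the other hand, $|G(w)|\le\int|g(w+\gamma(y))|\chi(y)\,dy$ for a fixed $\chi\in C_c^\infty$ with $\chi\ge\one_B$. By \eqref{eq:vdc} and \eqref{eq:nonres}, this convolution has Fourier multiplier $O((1+|\xi|)^{-1/d})$. Hence $\|G\|_2\lesssim\|g\|_{p_0}$. Since $p_0<2$, interpolation with \eqref{eq:Linfty} gives $\|G\|_2\lesssim\lambda^{-c}\|g\|_2$.

This proves Proposition~\ref{prop:torus} and Theorem~\ref{thm:smoothing}, subject to Lemma~\ref{lem:PET}.

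\subsection{Proof of the basic estimate, Lemma~\ref{lem:PET}}\label{sec:PET}

Rotate $\R^n$ so that $v_m$ is parallel to the first coordinate axis. Write $y=(s,y')$ and $\Gamma(s)=\gamma(s,y')$. By triangularity, the vector-valued polynomial $\Gamma$ has degree $D=D_m$ in $s$. Its leading coefficient is $\alpha\mathbf e_m$, where $\alpha\ne0$ is independent of $y'$ and $\mathbf e_m$ is the last basis vector of $\R^m$.

\smallskip
\noindent\emph{Step 1: removing the phase.}
If $F$ is supported in $[-2,2]$, the Cauchy--Schwarz inequality gives $|\int F|\lesssim\|F\|_{U^{d+1}(\R)}$. This norm is unchanged when $F$ is multiplied by $e(q)$ for a real polynomial $q$ of degree at most $d$. Apply these facts to the $s$-integral in \eqref{eq:duality}, for each fixed $z$ and $y'$. H\"older's inequality then gives
\begin{equation}\label{eq:nophase}
\Big|\int fG\Big|^{2^{d+1}}\lesssim\int\Big|\int_\R\int_{\T^m}b(s,\theta)\prod_{\omega\in\{0,1\}^{d+1}}\J^{d+1-|\omega|}f\big(z-\Gamma(s+\omega\cdot h)\big)\,dz\,ds\Big|\,d\theta .
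\end{equation}
Here $\theta=(y',h)$ ranges over a bounded box, and $b$ is a product of translates of $\eta$ and $\overline\eta$. In particular, $|b|\le1$ and $b$ vanishes for $|s|>2$.

If $D=1$, the $z$-integral of the product equals $\int\D_{-\alpha h}f(z)\,dz$. The right side of \eqref{eq:nophase} is then at most a constant times
\[
\int_{\T^{d+1}}\int_{\T^{m-1}}\Big|\int_\T\D_hf(u,t)\,dt\Big|\,du\,dh\le[f]_{d+2}^{1/2},
\]
and we are done. Assume from now on that $D\ge2$.

\smallskip
\noindent\emph{Step 2: reduction to linear polynomials.}
We will add further real shift variables to the list $h$. Degrees and leading coefficients refer to the variable $s$, and coefficients are regarded as polynomials in $\theta=(y',h)$.

Let $\mathcal M$ be the set of finite sums $q=\sum_in_i\Gamma(s+L_i(h))$, with integers $n_i$ and linear forms $L_i$. Taylor's formula gives
\[
q=\sum_{j\ge0}\frac{M_j(h)}{j!}\,\Gamma^{(j)}(s),\qquad M_j=\sum_in_iL_i^{\,j}.
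\]
Considering the first $M_j$ that is not identically zero, we see that
\begin{equation}\label{eq:leading}
\text{the leading coefficient of every nonzero $q\in\mathcal M$ is parallel to $\mathbf e_m$.}
\end{equation}

A \emph{family} is a finite set $\Q\subset\mathcal M$ that contains $0$ and in which any two distinct elements differ by a polynomial that is nonconstant in $s$. We consider expressions
\[
I=\int\Big|\int_\R\int_{\T^m}b(s,\theta)\prod_{q\in\Q}f_{q,\theta}\big(z-q(s,\theta)\big)\,dz\,ds\Big|\,d\theta ,
\]
with $\theta$ in a bounded box, $b$ bounded as above, and $|f_{q,\theta}|\le1$. Call $q$ \emph{clean} if $f_{q,\theta}$ is $f$ for all $\theta$, or is $\overline f$ for all $\theta$.

After a translation in $z$, the right side of \eqref{eq:nophase} has this form with $\Q=\{\Gamma(s+\omega\cdot h)-\Gamma(s)\}_\omega$. This is a family because $D\ge2$, and all its elements are clean.

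Suppose that $\Q$ has an element of degree at least two, and that all such elements are clean. Choose a nonzero $q_*\in\Q$ of least degree. The Cauchy--Schwarz inequality in $(z,\theta)$ removes the factor $f_{0,\theta}(z)$ and doubles the variable $s$ to the pair $s,s+h'$, where $|h'|\le4$. Each nonzero $q\in\Q$ then gives two factors, with arguments $z-q(s)$ and $z-q(s+h')$.

If $q$ has degree one, these two arguments differ by a quantity independent of $s$, and we merge the two factors into one. Finally, translate $z$ by $q_*(s)$. We obtain $I^2\lesssim I'$, where $I'$ is an expression of the same kind, with parameters $(\theta,h')$, for
\[
\Q'=\{q(s)-q_*(s):\ q\in\Q\setminus\{0\}\}\ \cup\ \{q(s+h')-q_*(s):\ q\in\Q,\ \deg q\ge2\}.
\]
This set is a family. Indeed, $q(s+h')-q(s)$ is nonconstant when $\deg q\ge2$. For $q\ne\tilde q$, the polynomial $q(s+h')-\tilde q(s)$ is nonconstant, as one sees by setting $h'=0$.

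We next check which elements of $\Q'$ are clean.
\begin{itemize}
\item If $\deg q_*=1$, then $\Q'$ still has elements of degree at least two. They come from such elements of $\Q$, so they are clean.
\item If $\deg q_*\ge2$, then no factors were merged, and all elements of $\Q'$ are clean.
\end{itemize}

Let $w_j$ be the number of distinct leading coefficients among the elements of degree $j$. Passing from $\Q$ to $\Q'$ preserves $w_j$ for $j>\deg q_*$, and reduces $w_j$ by one for $j=\deg q_*$. So $(w_D,\dots,w_1)$ decreases in lexicographic order. After finitely many steps, whose number depends only on $\gamma$ and $d$, all elements have degree at most one. The last step, if there was one, had $\deg q_*\ge2$. Hence all elements of the final family are clean.

\smallskip
\noindent\emph{Step 3: linear polynomials.}
By \eqref{eq:leading}, the nonzero elements of the final family have the form
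\[
q_j(s,\theta)=q_j(0,\theta)+s\,c_j(\theta)\,\mathbf e_m\qquad(1\le j\le r),
\]
where the $c_j$ are nonzero polynomials. Let $\varepsilon\in(0,1)$. The set of $\theta$ for which some $|c_j(\theta)|$ is less than $\varepsilon$ has measure $O(\varepsilon^c)$.

Fix any other $\theta$, and fix $u\in\T^{m-1}$. The remaining integral has the form
\[
\Lambda=\int_\R\int_\T b(s)F_0(t)\prod_{j=1}^rF_j(t-c_js)\,dt\,ds,
\]
where $|F_j|\le1$ and $F_0$ is $f(u,\cdot)$ or its conjugate. Substitute
\[
s=s'+s_1+\dots+s_r,\qquad t=t'+s_0+c_1s_1+\dots+c_rs_r,
\]
and average over $(s_0,\dots,s_r)\in[0,1]^{r+1}$. The variable $s'$ stays in a bounded interval. The factor $b$ is independent of $s_0$, and for $j\ge1$ the factor $F_j$ is independent of $s_j$. By \eqref{eq:box} and H\"older's inequality in $(s',t')$,
\[
|\Lambda|^{2^{r+1}}\lesssim\int_{[-1,1]^{r+1}}\Big|\int_\T\D_{(k_0,\,c_1k_1,\dots,\,c_rk_r)}F_0(t)\,dt\Big|\,dk .
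\]
The image of Lebesgue measure on $[-1,1]$ under $k\mapsto c_jk \bmod1$ has density $O(\varepsilon^{-1})$. Therefore
\[
|\Lambda|^{2^{r+1}}\lesssim\varepsilon^{-r}\int_{\T^{r+1}}\Big|\int_\T\D_hF_0(t)\,dt\Big|\,dh\le\varepsilon^{-r}\|f(u,\cdot)\|_{U^{r+2}}^{2^{r+1}} .
\]
Integrating in $u$ and $\theta$ and combining the three steps, we obtain
\[
\Big|\int fG\Big|^C\lesssim\varepsilon^c+\varepsilon^{-C}[f]_{r+2}^{\,c}.
\]
Optimizing in $\varepsilon$ proves the lemma, with $\ell_0=r+2$.\qed

\section{Applications}\label{sec:applications}

\subsection{Proof of Theorem~\ref{thm:variable}}
Let $F$ be a test function, and let $F_\tau(z)$ be its Fourier transform in $x$. The Fourier transform in $x$ of the integral in the theorem is
\[
\int_{a<|y|<b}F_\tau(z-\gamma(y))\,e(-\tau P_z(y))\,K(y)\,dy .
\]
Since $-\tau P_z\in\P$, its absolute value is at most $\C F_\tau(z)$. Apply Theorem~\ref{thm:main} with $p=2$ for each $\tau$, and then Plancherel's theorem.\qed

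\subsection{Proof of Theorem~\ref{thm:WW}}
By Calder\'on's transference principle \cite{Cal68}, the $L^p$ bound for $M$ gives a maximal inequality on $X$ that dominates the averages in question. So it suffices to treat $f=h\circ S^w-h$ with $h\in L^\infty(X)$ and $w\in\R^m$. These functions span a dense subspace of the functions in $L^p(X)$ with conditional expectation zero.

Let $\eta\in C^1$ be supported in $B$, and put
\[
W_r(x)=\sup_{P\in\P}\Big|r^{-n}\int f(S^{\gamma(y)}x)\,e(P(y))\,\eta(y/r)\,dy\Big| .
\]
For $r\ge1$ we have $|\delta_r\xi|\ge r|\xi|$, and hence
\[
|e(w\cdot\xi)-1|\,(1+|\delta_r\xi|)^{-\sigma}\le C_w\,r^{-\sigma}.
\]
Apply Theorem~\ref{thm:smoothing} to $-\gamma$, rescale, and transfer the resulting inequality to $X$. This gives $\|W_r\|_{L^2(X)}\le C_{w,\eta}\,r^{-\sigma}\|h\|_{L^2(X)}$.

It follows that $W_{\rho^j}\to0$ almost everywhere as $j\to\infty$, for each $\rho>1$. Since $f$ is bounded, the theorem follows on letting $\rho\to1$ and letting $\eta$ tend in $L^1$ to the indicator function of the unit ball.\qed

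\section{Some open problems}\label{sec:open}

1.\ The resonant case of the problem of Pierce and Yung asks for Theorem~\ref{thm:main} with $\P=\Pi_d$. A natural first step is an inverse form of Theorem~\ref{thm:smoothing}. If $f\mapsto A_{P_z}f(z)$ has large norm, is there a single polynomial $Q$ on $\R^m$ such that $P_z(y)$ is close to $Q(z)-Q(z-\gamma(y))$ for many $z$, with polynomial bounds?

2.\ The exponent $\sigma$ produced here is very small, because of the PET induction. What is the best exponent for the operator \eqref{eq:planar}?

3.\ Does Theorem~\ref{thm:smoothing} hold for real analytic $\gamma$ and finite-dimensional spaces of real analytic phases? The arguments of \S\ref{sec:structured} and \S\ref{sec:lowering} use polynomials only through \eqref{eq:vdc}, so the main issue is a substitute for Lemma~\ref{lem:PET}.

4.\ Is there an analogue of Theorem~\ref{thm:main} on $\ell^p(\Z^m)$, or on nilpotent Lie groups?

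\end{document}
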